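\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}

\newtheorem{mainthm}{Theorem}
\newtheorem{mainconj}{Conjecture}
\renewcommand{\themainconj}{\Roman{mainconj}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cA}{\mathcal A}
\newcommand{\sY}{\mathscr Y}
\newcommand{\val}{\mathsf v}
\newcommand{\trop}{\mathfrak{trop}}
\newcommand{\st}{\mathrm{st}}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Family Floer mirror spaces for nodal fibrations and K3 surfaces}
\author{Claude}
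\date{Autonomous unpublished manuscript}

\begin{abstract}
Yuan proved his non-archimedean SYZ conjecture for the Gross fibration on a toric Calabi--Yau manifold. We prove a local-to-global form of this theorem. We also establish the conjecture, including its Floer-theoretic duality condition, for every graded nodal Lagrangian fibration on a closed or convex symplectic four-manifold. For a compact Calabi--Yau surface, the conjecture holds exactly when the K\"ahler class is orthogonal to a nonzero isotropic integral class. In particular it holds for every polarized K3 surface, and the mirror is a non-archimedean K3 surface. Finally, we give a rigid projective Calabi--Yau sixfold on which it fails for every K\"ahler form, under a mild convention on singular fibers.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Strominger--Yau--Zaslow conjecture \cite{SYZ} describes mirror symmetry as a duality of torus fibrations. Yuan \cite{Y1} gave it a precise form over the Novikov field $\Lambda=\C((T^{\R}))$. To the smooth part $\pi_0:X_0\to B_0$ of a Lagrangian fibration, family Floer theory attaches an affinoid torus fibration $\pi_0^\vee:X_0^\vee\to B_0$, glued by counts of holomorphic disks \cite{Y0}. The problem is to extend $\pi_0^\vee$ over the singular locus.

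\begin{mainconj}[Yuan \cite{Y1}]\label{conj}
A Calabi--Yau manifold $(X,\omega)$ carries a Lagrangian fibration $\pi:X\to B$ with graded fibers for which there are a $\Lambda$-analytic space $\sY$ and a tropically continuous surjection $f:\sY\to B$ such that:
\begin{itemize}
\item[(i)] the singular loci of $\pi$ and $f$ are the same set $\Delta$;
\item[(ii)] the two induced integral affine structures on $B_0=B\setminus\Delta$ agree;
\item[(iii)] the restriction $f_0$ of $f$ over $B_0$ is isomorphic to $\pi_0^\vee$.
\end{itemize}
\end{mainconj}

The main theorem of \cite{Y1} verifies this for the Gross fibration on a toric Calabi--Yau manifold. Its proof computes all wall-crossing maps from a torus action and a superpotential. Neither is available on a K3 surface. We show that the global computation can be avoided.

We call a fibration on a four-manifold \emph{nodal} if $\Delta$ is discrete and each singular fiber has exactly one critical point, of focus-focus type. We call $\pi$ \emph{admissible} if it satisfies the hypotheses under which $\pi_0^\vee$ is defined (\S\ref{s_floer}).

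\begin{mainthm}\label{thm_main}
Conjecture \ref{conj}, including {\rm(iii)}, holds for
\begin{enumerate}
\item every graded nodal fibration on a symplectic four-manifold that is closed or convex at infinity;
\item in any dimension, every admissible fibration of Gross type (Definition \ref{def_gross}).
\end{enumerate}
Moreover, $\sY$ is smooth, $f$ is proper, and near each point of $\Delta$ the map $f$ is isomorphic to a model in the sense of \S\ref{ss_model}. Such an extension of $\pi_0^\vee$ is unique.
\end{mainthm}

\subsection{Main result for compact manifolds}
Theorem \ref{thm_main} lets us decide the conjecture for all compact surfaces.

\begin{mainthm}\label{thm_surface}
Let $X$ be a compact complex surface with trivial canonical bundle and a K\"ahler form $\omega$. Conjecture \ref{conj} holds for $(X,\omega)$ if and only if there is a nonzero $e\in H^2(X;\Z)$ with $e^2=e\cdot[\omega]=0$. In particular, it holds whenever $[\omega]$ is rational.

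If $X$ is a K3 surface and such an $e$ exists, then $\pi$ can be chosen nodal. For every nodal $\pi$, the mirror $\sY$ is a K3 surface: it is smooth, proper and connected, its canonical bundle is trivial, and $H^1(\sY,\cO_\sY)=0$.
\end{mainthm}

The necessity of the condition on $e$ follows at once from a theorem of Entov and Verbitsky \cite{EV}; our contribution is the rest. In higher dimensions a rational K\"ahler class does not suffice.

\begin{mainthm}\label{thm_counter}
There is a smooth projective sixfold $X$ with trivial canonical bundle, $H^1(X,T_X)=0$ and $h^{1,0}=h^{2,0}=0$, with the following property. No K\"ahler form on $X$ admits a Lagrangian fibration with graded fibers for which $\pi_1(X_0)\to\pi_1(X)$ is surjective.
\end{mainthm}

The condition on $\pi_1$ holds whenever the union of the singular fibers has topological codimension at least two. The introduction of \cite{Y1} records a suggestion that rigid Calabi--Yau manifolds may violate the conjecture. Theorem \ref{thm_counter} gives such an example, with infinite fundamental group.

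\subsection{Main result in general}
The second case of Theorem \ref{thm_main} concerns fibrations whose singularities look like those of Gross fibrations to holomorphic disks of bounded area.

\begin{defn}\label{def_gross}
A fibration $\pi:X\to B$ is \emph{of Gross type} if for every $p\in\Delta$ and $E>0$ there are
\begin{itemize}
\item a Gross fibration $\pi':X'\to B'$ on a toric Calabi--Yau manifold, as in \cite[\S6]{Y1};
\item a homeomorphism $\chi$ from a neighborhood $U$ of $p$ onto an open set $U'\subset B'$, matching the singular loci;
\item open sets $N\supset\pi^{-1}(U)$ and $N'\supset\pi'^{-1}(U')$, compatible almost complex structures $J$ on $X$ and $J'$ on $X'$, and a symplectomorphism $\Psi:N\to N'$ with $\Psi_*J=J'$ and $\pi'\circ\Psi=\chi\circ\pi$ over $U$,
\end{itemize}
such that all holomorphic stable disks of area at most $E$ bounded by smooth fibers over $U$ and $U'$ lie in $N$ and $N'$ respectively.
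\end{defn}

A Gross fibration is of Gross type, with $N=X$. Thus Theorem \ref{thm_main}(2) contains the case treated in \cite{Y1}, which we use as the local input. Compact examples exist in every dimension $n\ge2$ (\S\ref{ss_products}).

\begin{rmk}
We do not prove that $\sY$ is algebraic. We do not treat four-dimensional fibers that are more degenerate than nodal ones. For $n\ge3$ we cannot remove the condition on disks in Definition \ref{def_gross}.
\end{rmk}

\subsection{Relation to the literature}
After \cite{Y1}, explicit family Floer mirrors were found for the conifold \cite{Y2}, for $A_n$ singularities \cite{Y3}, and for a fibration on $Gr(2,4)$ \cite{YY}. The K3 case is proposed as a goal in \cite{Y0,Y3}. Disks on elliptic K3 surfaces were studied by Lin \cite{Lin}, and some non-compact family Floer mirrors by Cheung and Lin \cite{CL}. Yuan \cite{Y4} recently gave a non-compact example without a global SYZ fibration.

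Kontsevich and Soibelman \cite{KS} built analytic K3 surfaces from affine data by a scattering algorithm, and the local model used here originates with them. The closest Floer-theoretic results are those of Groman and Varolgunes \cite{GV} and of Groman \cite{Gr}. They construct mirrors of four-manifolds from relative symplectic cohomology; \cite{Gr} includes K3 surfaces and some non-nodal fibers. Those mirrors are not known to agree with $X_0^\vee$ (a comparison is conjectured in \cite{GV}), so these works do not give (iii).

Three ideas in our proof have counterparts in \cite{GV,Gr}: Hartogs extension, lifting functions from small energy windows, and excluding curves of index $-1$. We apply them to the disk-counting mirror, with different proofs.

\subsection{Outline of the construction}
In \S\ref{s_A} we show that, for generic $J$, disks of area at most $E$ bounded by fibers close to a nodal fiber stay near that fiber. Hence $\pi_0^\vee$ agrees with the local mirror modulo $T^E$ near the node (\S\ref{s_floer}). The neighborhood on which this holds may shrink to a point as $E\to\infty$. The main analytic result, Theorem \ref{thm_rigid}, shows that such approximate agreements force an exact isomorphism on a fixed neighborhood. We prove Theorem \ref{thm_main} in \S\ref{s_match}, and Theorems \ref{thm_surface} and \ref{thm_counter} in \S\ref{s_compact}.

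\section{A side: nodal Lagrangian fibrations}\label{s_A}

\subsection{Lagrangian fibration}\label{ss_fib}
A Lagrangian fibration is a proper continuous surjection $\pi:X\to B$ onto a topological manifold which is a smooth bundle of Lagrangian tori over a connected dense open set $B_0$. It is \emph{graded} if these tori have zero Maslov class for a fixed trivialization of the canonical bundle. Areas are divided by $2\pi$, as in \cite{Y1}.

In this section $X$ has real dimension four and $\pi$ is graded and nodal. \emph{Convex at infinity} means that $X$ has a compatible almost complex structure and an exhausting function that is strictly plurisubharmonic outside a compact set. All almost complex structures are compatible and agree with this one outside a compact set.

The standard example is the Gross fibration
\[
\pi_\st:X_\st=\C^2\setminus\{z_1z_2=1\}\to\R^2,\qquad
\pi_\st=\bigl(\tfrac12(|z_1|^2-|z_2|^2),\ \log|z_1z_2-1|\bigr),
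\]
with its complex structure $J_\st$. Its singular fiber $\pi_\st^{-1}(0)$ is an immersed sphere with one transverse double point, at the origin.

\begin{lem}\label{lem_st}
If $\pi_\st^{-1}(s,\rho)$ bounds a nonconstant holomorphic disk in $X_\st$, then $\rho=0$, $s\ne0$, and $\pi_\st$ maps the disk into the segment from $(0,0)$ to $(s,0)$.
\end{lem}

\begin{proof}
On the disk, $z_1z_2-1$ has no zero and has constant modulus on the boundary. So $z_1z_2$ is constant, and $|z_1|,|z_2|$ are constant on the boundary. If $z_1z_2\neq0$, both coordinates are constant for the same reason. Otherwise the disk lies in a coordinate axis, and the maximum principle applies.
\end{proof}

Germs of nodal fibrations have moduli, but these can be removed by an arbitrarily localized change.

\begin{thm}[Symington {\cite[\S4 and Corollary 5.4]{Sym}}; see {\cite[Theorems 6.17 and 8.5]{Evans}}]\label{thm_sym}
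Let $p\in\Delta$. There are an open disk $D\ni p$ and a homeomorphism $\chi$ from $D$ onto a neighborhood of $0$ in the base of $\pi_\st$, integral affine away from $p$, with the following property. For every smaller disk $D'\ni p$ there is a symplectomorphism $\Psi:\pi^{-1}(D)\to\pi_\st^{-1}(\chi(D))$ with $\pi_\st\circ\Psi=\chi\circ\pi$ outside $\pi^{-1}(D')$.
\end{thm}

Fix $D_2\Subset D_1\Subset D$ whose images under $\chi$ are open squares centered at $0$, and put $N=\pi^{-1}(D_1)$. For $D'\Subset D_2$, let $\pi'$ equal $\chi^{-1}\circ\pi_\st\circ\Psi$ on $\pi^{-1}(D)$ and $\pi$ elsewhere. This is again a graded nodal fibration. We call it a \emph{standardization of $\pi$ in $D'$}, and write $F=\pi'^{-1}(p)$.

\subsection{Holomorphic disks}
A \emph{disk with corners} on $F$ is a continuous map $(\mathbb D,\partial\mathbb D)\to(X,F)$ of finite energy. It is smooth and $J$-holomorphic away from finitely many boundary points, which map to the double point, and between these points its boundary lifts to the sphere.

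We use the decomposition theorem of Lazzarini \cite{Laz}, extended to immersions by Perrier \cite[Theorem 1]{Per}. It implies that if a closed Lagrangian with at most transverse double points bounds a nonconstant disk with corners, then it bounds a \emph{simple} one, that is, one whose injective points are dense.

\begin{prop}\label{prop_generic}
{\rm(a)} For each smooth fiber of $\pi$ there is a $J$ for which it bounds no nonconstant stable disk.

{\rm(b)} For each standardization there is a $J$, equal to $\Psi^*J_\st$ on $\overline N$, with no nonconstant spheres and no nonconstant disks with corners on $F$.
\end{prop}

\begin{proof}
We prove (b). Simple spheres have virtual dimension $-2$. Simple disks with corners $x_1,\dots,x_k$ have virtual dimension $-1+\sum_i(1-\deg x_i)$, where $\deg$ is the degree of an ordered double point of the graded immersion \cite{AJ}.

In $X_\st$ the sphere is special Lagrangian for $dz_1\wedge dz_2/(z_1z_2-1)$. Its tangent planes at the double point are $V=\{z_2=i\bar z_1\}$ and $iV$. Both K\"ahler angles are $\pi/2$, so both ordered double points have degree $1$. The trivialization of the canonical bundle coming from $X$ is homotopic on $N$ to the one coming from $X_\st$. Indeed, both make a smooth fiber $L\subset N$ graded, and $H^1(N;\Z)\to H^1(L;\Z)$ is injective. So every simple disk with corners has virtual dimension $-1$.

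Start with any $J$ equal to $\Psi^*J_\st$ on $\overline N$, and perturb it on the complement of $\overline N$. If $X$ is non-compact, perturb only inside a large sublevel set of the exhausting function; by the maximum principle this set contains all the curves in question. No nonconstant sphere lies in $\overline N$, and by Lemma \ref{lem_st} neither does a nonconstant disk with corners on $F$. Thus every simple curve has an injective point where $J$ is perturbed. The usual transversality argument \cite[Chapter 3]{MS} shows that for generic $J$ there are no simple curves, and hence no nonconstant curves.

The proof of (a) is the same, with no corners and no constraint on $J$ over $\overline N$.
\end{proof}

\begin{prop}\label{prop_confine}
Let $J$ be as in Proposition \ref{prop_generic}(b), and consider stable disks bounded by smooth fibers of $\pi'$.
\begin{itemize}
\item[(a)] There is $\epsilon>0$, independent of $D'$, $\Psi$ and $J$, such that disks of area at most $4\epsilon$ with boundary over $D_2$ lie in $N$.
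\item[(b)] For every $E>0$ there is a neighborhood $U_E\subset D_2$ of $p$ such that disks of area at most $E$ with boundary over $U_E$ lie in $N$.
\end{itemize}
\end{prop}

\begin{proof}
(a) A disk that leaves $N$ crosses the fixed K\"ahler region $\pi_\st^{-1}(\chi(D_1\setminus D_2))$. Apply the monotonicity lemma there.

(b) Suppose not. Since there are no spheres, we obtain disks $\xi_k:\mathbb D\to X$ of area at most $E$, with boundary over points $q_k\to p$. After reparametrization, $\xi_k(0)\notin N$. The images lie in a fixed compact set, and no sphere can bubble off. A subsequence therefore converges in $C^\infty_{\mathrm{loc}}$ on the open disk, and weakly in $W^{1,2}$, to a $J$-holomorphic map $\xi$ of finite energy with $\xi(0)\notin N$. The trace map $W^{1,2}(\mathbb D)\to L^2(\partial\mathbb D)$ is compact. Hence almost all radial limits of $\xi$ lie in $F$.

We claim that $\dist(\xi(z),F)\to0$ as $|z|\to1$. The mean value inequality \cite[\S4.3]{MS} gives $(1-|z|)\,|d\xi(z)|\to0$. Suppose that $\dist(\xi(z),F)\ge2d$ at points with $|z|=1-r$ and $r$ arbitrarily small. Then $\dist(\xi,F)\ge d$ on an arc of angle $r$ in the circle $|z|=1-r$. Almost every radial segment from this arc to $\partial\mathbb D$ has an image of length at least $d$. By Cauchy--Schwarz, $\int_{|z|>1-r}|d\xi|^2\ge d^2/2$, which is impossible for small $r$.

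So $\xi$ maps a collar of $\partial\mathbb D$ into $N$. There it is a pair of bounded holomorphic functions $(z_1,z_2)$ with
\[
|z_1z_2-1|\to1,\qquad |z_1|-|z_2|\to0\qquad\text{as }|z|\to1 .
\]
By Schwarz reflection, $w=z_1z_2$ extends holomorphically across $\partial\mathbb D$. If $w\equiv0$, then $z_1$ and $z_2$ tend to zero at the boundary and so vanish identically. Unique continuation then makes $\xi$ constant, contrary to $\xi(0)\notin N$.

Thus $w$ has finitely many zeros on $\partial\mathbb D$. At these zeros, $\xi$ tends to the double point. Near any other boundary point we have $|z_i^2/w|\to1$, so $z_1$ and $z_2$ extend holomorphically by reflection. Therefore $\xi$ is a nonconstant disk with corners on $F$, which contradicts the choice of $J$.
\end{proof}

\section{B side: rigidity of the Kontsevich--Soibelman model}\label{s_B}

\subsection{Affinoid torus fibrations}
We use Berkovich spaces and write $\val=-\log|\cdot|$. An affinoid torus fibration is locally isomorphic to the map $\trop=(\val(z_1),\dots,\val(z_n))$ on the analytic torus \cite[\S4]{KS}.

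For a proper map $f:Y\to B$, put $\cO=f_*\cO_Y$ and $Y|_U=f^{-1}(U)$. For a germ $g\in\cO_q$, let $\val_q(g)$ be the minimum of $\val(g)$ on $f^{-1}(q)$. This is continuous in $q$ for all the maps considered below. Let $\cO^{>c}$ be the sheaf of sections with $\val_q>c$ at all points, and set
\[
\cQ^E=\cO^{>0}/\cO^{>E}.
\]
Sections and cohomology on a compact subset of $B$ refer to the restricted sheaf.

In a torus chart, an integral affine function $\varphi=c+\langle m,\cdot\rangle$ determines the monomial $z^\varphi=T^cz^m$, with $\val_q(z^\varphi)=\varphi(q)$.

\begin{lem}\label{lem_torus}
The following hold in a torus chart.
\begin{itemize}
\item[(a)] If $W$ is compact and convex, then $H^i(W,\cQ^E)=0$ for $i>0$. Every section of $\cQ^E$ on $W$ is represented by a finite sum of terms $c_\varphi z^\varphi$ with $c_\varphi\in\C$ and $\varphi>0$ on $W$. Consequently $\cO^{>0}=\varprojlim_E\cQ^E$.
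\item[(b)] A section of $\cQ^E$ over an open set is zero if its germs vanish on a dense subset.
\item[(c)] If $\eta_1,\dots,\eta_n\in\cO^{>0}$, then $z_i\mapsto z_i(1+\eta_i)$ is an automorphism over the base. If all $\val_q(\eta_i)\ge E$, it changes each germ $g$ by a term of valuation at least $\val_q(g)+E$.
\end{itemize}
\end{lem}

\begin{proof}
Expanding in monomials gives $\cQ^E=\bigoplus_\varphi\C_{\{0<\varphi\le E\}}$, where $\C_S$ is the constant sheaf on $S$ extended by zero. The cohomology of one summand on $W$ is that of the pair $(W\cap\{\varphi\le E\},\,W\cap\{\varphi\le0\})$. Both sets are convex or empty, which gives the first two claims in (a). A compatible system of sections is then a uniformly Cauchy sequence on $W$, which gives the third.

If $z^\varphi$ survives in a germ at $q$, it survives at all nearby points where $\varphi\le\varphi(q)$. These form a set with nonempty interior, which proves (b).

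The estimate in (c) holds for monomials, hence for series. On the affinoid algebra of a small polytope, the substitution is therefore the identity plus an operator of norm less than one, so it is invertible.
\end{proof}

\begin{defn}
An \emph{$E$-isomorphism} between affinoid torus fibrations $Z,Z'$ over $U$ is a family of isomorphisms $\phi_\alpha:Z|_{U_\alpha}\to Z'|_{U_\alpha}$ over an open cover of $U$ such that, on overlaps,
\[
\val_q(\phi_\alpha^*g-\phi_\beta^*g)\ge\val_q(g)+E\qquad\text{for all germs }g .
\]
\end{defn}

An $E$-isomorphism identifies the sheaves $\cQ^{E'}$ of $Z$ and $Z'$ for all $E'\le E$, compatibly with the projections between them.

\subsection{The model}\label{ss_model}
Let $h\in\Lambda[u_1^{\pm1},\dots,u_{n-1}^{\pm1}]$ have tropical polynomial $h_{\mathrm{trop}}$, with corner locus $\Pi\subset\R^{n-1}$. We assume that at each $s$, the exponents attaining the minimum in $h_{\mathrm{trop}}(s)$ are the vertices of a unimodular simplex. Let $a_0,b_0$ be continuous functions with $a_0+b_0=h_{\mathrm{trop}}$. The associated \emph{model} is the smooth space $M=\{xy=h(u)\}^{\mathrm{an}}$ with the map $f=(s,t):M\to\R^{n-1}\times\R$ given by
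\[
s=\val(u),\qquad t=\min\{\val(x)-a_0(s),0\}-\min\{\val(y)-b_0(s),0\}.
\]
Up to a change of coordinates on the base, this is the map constructed in \cite[\S\S3, 6]{Y1}, following \cite[\S8]{KS}. It is a proper, tropically continuous surjection with singular locus $\Delta=\Pi\times\{0\}$.

Put $a=a_0(s)+t$ and $b=b_0(s)-t$. Then $\val(x)\ge a$ and $\val(y)\ge b$ everywhere. Where $t<0$ or $s\notin\Pi$, the functions $(u,x)$ form a torus chart with affine coordinates $(s,a)$. Where $t>0$ or $s\notin\Pi$, the same holds for $(u,y)$ and $(s,b)$. The fiber over $(s,0)$ is
\[
\{\val(u)=s,\ \val(x)\ge a_0(s),\ \val(y)\ge b_0(s)\}.
\]

A \emph{box} is a set $P=\{s\in\overline V,\ a\ge a_1,\ b\ge b_1\}$, where $V$ is an open cube and the constants satisfy $a_1<a_0$ and $b_1<b_0$ on $\overline V$. Its preimage is the affinoid domain $\{\val(u)\in\overline V,\ \val(x)\ge a_1,\ \val(y)\ge b_1\}$. Each point $(s,0)$ has a neighborhood basis of boxes.

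Give $x,y,u$ the weights $1,-1,0$. Let $\cA_s$ be the ring of germs of analytic functions of $u$ along $\trop^{-1}(s)$, with valuation $\val_s$.

\begin{lem}\label{lem_weight}
Every germ $g$ at $q=(s,t)$ is uniquely a convergent sum $\sum_{k\in\Z}g_k$, where
\[
g_k\in\begin{cases}
x^k\cA_s&\text{if }t<0,\text{ or }t=0\text{ and }k\ge0,\\
y^{-k}\cA_s=x^kh^{-k}\cA_s&\text{if }t>0,\text{ or }t=0\text{ and }k\le0.
\end{cases}
\]
Writing $g_k=x^kc_k$ with $c_k\in\cA_s[1/h]$, we have
\[
\val_q(g_k)=\val_s(c_k)+k\,(a_0(s)+t),\qquad \val_q(g)=\min_k\val_q(g_k).
\]
\end{lem}

\begin{proof}
For $t\ne0$ this is the Laurent expansion in a torus chart. For $t=0$, a function over a box is a convergent series $\sum_{i,l\ge0}c_{il}(u)x^iy^l$, and we substitute $xy=h$. The inequalities $\val(x)\ge a_0$ and $\val(y)\ge b_0$ give the formulas as lower bounds. Equality holds at the Gauss point in the coordinates $(u,x)$ with valuations $(s,a_0(s))$, which lies in the fiber. This also gives uniqueness.
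\end{proof}

\subsection{Vanishing and extension}
Let $j$ denote the inclusion of the complement of $\Delta$.

\begin{lem}\label{lem_vanish}
For a model and any $E>0$:
\begin{itemize}
\item[(a)] $H^i(P,\cQ^E)=0$ for every box $P$ and every $i>0$;
\item[(b)] the natural map $\cQ^E\to j_*j^*\cQ^E$ is an isomorphism.
\end{itemize}
\end{lem}

\begin{proof}
By Lemma \ref{lem_weight}, $\cQ^E$ is the direct sum of its weight components $\cQ_k$. Let $k\ge0$, and let $\Sigma=\{s\}\times[t_1,t_2]$ be a vertical segment. On $\Sigma$, the weight $k$ part of $\cO^{>c}$ is a subsheaf of the constant sheaf $x^k\cA_s[1/h]$, and its stalks increase with $t$. Such a sheaf is a filtered union of finite direct sums of sheaves $\C_\Sigma$ and $\C_{\{s\}\times(\tau,t_2]}$ with $\tau\ge t_1$. The latter have no cohomology. Taking $c=0$ and $c=E$, we get
\begin{equation}\label{eq_segment}
H^0(\Sigma,\cQ_k)\xrightarrow{\ \sim\ }(\cQ_k)_{(s,t_1)},\qquad H^i(\Sigma,\cQ_k)=0\quad(i>0).
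\end{equation}
For $k<0$ the same holds with $t_2$ in place of $t_1$.

(a) Apply proper base change to the projection $P\to\overline V$. By \eqref{eq_segment}, the cohomology of $\cQ_k$ on $P$ equals its cohomology on the face $\{a=a_1\}$ if $k\ge0$, and on the face $\{b=b_1\}$ if $k<0$. These faces are convex subsets of torus charts, so Lemma \ref{lem_torus}(a) applies. Cohomology on a compact space commutes with direct sums, and (a) follows.

(b) Let $q=(s_0,0)\in\Delta$. If $\val_q(g)\le E$, then $\val_q(g_k)\le E$ for some $k$. This inequality persists on one of the two vertical half-lines from $q$, which proves injectivity.

Now let $\sigma$ be a section defined off $\Delta$ near a segment $\{s_0\}\times[-r,r]$. Represent the weights $k\ge0$ of its germ at $(s_0,-r)$ by a finite sum $\sum x^kc_k(u)$. Represent the weights $k<0$ of its germ at $(s_0,r)$ by a finite sum $\sum y^{-k}c_k(u)$. Let $g$ be the total of the two sums.

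For a small neighborhood $V$ of $s_0$, Lemma \ref{lem_weight} shows that $g$ is a section of $\cO^{>0}$ on $V\times[-r,r]$. We may also assume that $\sigma_k=g_k$ on $V\times\{-r\}$ for $k\ge0$, and on $V\times\{r\}$ for $k<0$. By \eqref{eq_segment}, $\sigma=g$ on $\{s\}\times[-r,r]$ for every $s\in V\setminus\Pi$. These segments are dense, so Lemma \ref{lem_torus}(b) gives $\sigma=g$ off $\Delta$ near $q$.
\end{proof}

\begin{lem}\label{lem_hartogs}
Let $U=V\times I$, where $V$ is an open cube and $I\ni0$ is an open interval. Let $K=\Delta\cap U$ or, if $n=2$, let $K\subset U$ be a compact rectangle containing $\Delta\cap U$.
\begin{itemize}
\item[(a)] Every $g\in\cO(U\setminus K)$ extends uniquely to $U$. If $\ell\in\{a,b,\pm s_i\}$ and $\val_q(g)\ge\ell(q)$ on $U\setminus K$, the same holds on $U$.
\item[(b)] Every automorphism of $M|_{U\setminus K}$ over the base extends uniquely to an automorphism of $M|_U$ over the base.
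\item[(c)] Suppose that open sets in the bases of two models are identified by a homeomorphism matching the singular loci. Then every isomorphism over the smooth locus extends uniquely over the singular locus.
\end{itemize}
\end{lem}

\begin{proof}
(a) Near the lower end of $I$ we have $g_k=x^kc_k(u)$, with $c_k$ analytic on $\trop^{-1}(V)$. This extends $g_k$ to $U$ for $k\ge0$. The upper end similarly extends $g_k$ for $k<0$. The extensions agree with $g_k$ on the connected set $U\setminus K$ by the identity principle. Each $\val_q(g_k)$ is affine in $t$. So the convergence of $\sum g_k$, and the inequalities $\val_q(g_k)\ge\ell$, pass from the two ends of $I$ to all of $I$. Uniqueness follows from Lemma \ref{lem_weight}.

(b) By (a), the pullbacks of $x,y,u_i^{\pm1}$ extend to $U$ and have valuations at least $a,b,\pm s_i$. They define a morphism $M|_U\to M$. It sends a point over $(s,t)$ to a point over $(s,t')$, with $t'$ between $0$ and $t$. The inverse automorphism extends in the same way, and the two extensions are mutually inverse by uniqueness in (a). Hence $t'=t$.

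(c) The pullbacks of the coordinates of the second model extend by (a). By continuity of $\val_q$, they satisfy the inequalities defining the corresponding singular fibers. So they define a morphism over the base. Its inverse is obtained in the same way.
\end{proof}

\subsection{Rigidity}

\begin{thm}\label{thm_rigid}
Let $M$ be a model, $p\in\Delta$, $U$ an open neighborhood of $p$, and $\epsilon>0$. There is a neighborhood $U'\subset U$ of $p$ with the following property. Let $Z$ be an affinoid torus fibration over $U\setminus\Delta$ such that
\begin{itemize}
\item[(A)] $Z$ is $\epsilon$-isomorphic to $M$ over $U\setminus\Delta$;
\item[(B)] for every $q\in\Delta\cap U$ and $E>0$, there is a neighborhood $U_{q,E}$ of $q$ such that $Z$ is $E$-isomorphic over $U_{q,E}\setminus\Delta$ to some model, under an identification of bases matching the singular loci.
\end{itemize}
Then $Z$ is isomorphic to $M$ over $U'\setminus\Delta$.
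\end{thm}

No compatibility between the approximate isomorphisms is assumed.

\begin{proof}
Divide $h$ and $y$ by a monomial, make a monomial change of the $u_i$, and rescale the coordinates. We may then assume that $p=(0,0)$, that $a_0(0)=b_0(0)=0$, and that
\[
h=1+u_1+\dots+u_d+r(u),\qquad d\ge1,
\]
where all coefficients of $r$ have positive valuation. Choose $0<\delta<\epsilon/3$ and $\kappa<1$ such that
\begin{equation}\label{eq_lip}
|r(u')-r(u)|\le\kappa\max_i|u'_i-u_i|
\quad\text{if }|\val(u_i)|<\delta\text{ and }|u_i'-u_i|<|u_i|\text{ for all }i .
\end{equation}
Choose a box $P\subset U$ around $p$ on which $|a|,|b|,|s_i|<\delta$. Let $U'$ be its interior.

\emph{Step 1: lifting the coordinates.} For $m\ge1$, consider the sequence
\begin{equation}\label{eq_ses}
0\to j_*\cQ_Z^{\epsilon}\xrightarrow{\ T^{m\epsilon}\ }j_*\cQ_Z^{(m+1)\epsilon}\to j_*\cQ_Z^{m\epsilon}\to0
\end{equation}
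of sheaves on $U$. Only surjectivity at points of $\Delta$ needs proof. By (B), near such a point the last map is isomorphic to the corresponding map for a model. By Lemma \ref{lem_vanish}(b), that map is the projection $\cQ^{(m+1)\epsilon}\to\cQ^{m\epsilon}$, which is surjective. So \eqref{eq_ses} is exact.

By (A) and Lemma \ref{lem_vanish}(b), we have $j_*\cQ_Z^\epsilon\cong\cQ_M^\epsilon$. Lemma \ref{lem_vanish}(a) gives $H^1(P,j_*\cQ_Z^\epsilon)=0$. Hence every section of $\cQ_M^\epsilon$ on $P$ lifts successively to all the sheaves $j_*\cQ_Z^{m\epsilon}$. By Lemma \ref{lem_torus}(a), the lifts converge to an analytic function on $Z|_{U'\setminus\Delta}$.

Apply this to $T^\delta x$, $T^\delta y$ and $T^\delta u_i$, and divide by $T^\delta$. We obtain functions $\tilde x,\tilde y,\tilde u_i$ on $Z|_{U'\setminus\Delta}$. For each local isomorphism $\phi_\alpha$ in (A), they differ from $\phi_\alpha^*x,\phi_\alpha^*y,\phi_\alpha^*u_i$ by terms of valuation greater than $\epsilon-\delta$.

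\emph{Step 2: correcting the equation.} The error $\tilde x\tilde y-h(\tilde u)$ has valuation greater than $\epsilon-2\delta$. Consider the map
\[
g\longmapsto\tilde x\tilde y-1-\tilde u_2-\dots-\tilde u_d-r(g,\tilde u_2,\dots,\tilde u_{n-1})
\]
on the complete space of functions $g$ with $\val(g-\tilde u_1)\ge\epsilon-2\delta$. By \eqref{eq_lip} it is a contraction of this space. Replace $\tilde u_1$ by its fixed point. Then $(\tilde x,\tilde y,\tilde u)$ is a morphism $\phi:Z|_{U'\setminus\Delta}\to M$. Its coordinates differ from those of $\phi_\alpha$ by terms of valuation at least $\epsilon-2\delta>\delta$.

\emph{Step 3: $\phi$ is an isomorphism.} Near a point of $U'\setminus\Delta$, either $(u,x)$ or $(u,y)$ is a torus chart of $M$. Its coordinates have valuation less than $\delta$. In this chart $\phi\circ\phi_\alpha^{-1}$ therefore has the form $z_i\mapsto z_i(1+\eta_i)$ with $\eta_i\in\cO^{>0}$. By Lemma \ref{lem_torus}(c), $\phi$ is an isomorphism over the base locally on $U'\setminus\Delta$, and hence globally.
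\end{proof}

\section{Family Floer mirror construction: review and locality}\label{s_floer}

\subsection{Statement}
A fibration is \emph{admissible} if $X$ is closed or convex at infinity in the sense of \cite{Y0}, and the smooth fibers are graded and have vanishing obstruction ideals. The last condition is independent of $J$ \cite{Y0}, and it holds for a fiber that bounds no nonconstant stable disk. So the fibrations in Theorem \ref{thm_main}(1) are admissible by Proposition \ref{prop_generic}(a). Fibers carry the spin structure of their invariant framing.

\begin{thm}[Yuan \cite{Y0}; see {\cite[\S4]{Y1}}]\label{thm_ff}
An admissible fibration determines an affinoid torus fibration $\pi_0^\vee:X_0^\vee\to B_0$, which induces the same integral affine structure as $\pi_0$. Up to isomorphism over $B_0$, it is independent of $J$ and of all other choices.
\end{thm}

\begin{thm}[Yuan {\cite[\S\S5--6]{Y1}}]\label{thm_local}
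For a Gross fibration, $\pi_0^\vee$ is isomorphic to the smooth part of a model, restricted to an open subset of its base. The identification of bases matches the singular loci. For $\pi_\st$ one has $h=1+u$.
\end{thm}

In the notation of \cite{Y1}, the model has $x=x_1$, $y=x_0$, $a_0=\psi_0$ and $t=\psi-\psi_0$. Our condition on $h$ holds because the fan is smooth.

\subsection{Gluing and locality}
We recall how $X_0^\vee$ is built. One covers $B_0$ by small polytopes with base points and takes a torus chart over each. The transition maps have the form
\begin{equation}\label{eq_glue}
z^\varphi\longmapsto z^\varphi\exp\Bigl\langle d\varphi,\ \sum_\beta\mathfrak f_{0,\beta}\,z^{E_\beta}\Bigr\rangle .
\end{equation}
Here $E_\beta$ is the area of the class $\beta$, viewed as an integral affine function on the base. We have $d\varphi\in H_1(L;\Z)$ and $\mathfrak f_{0,\beta}\in H^1(L)$, where $L$ is the fiber.

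The coefficient $\mathfrak f_{0,\beta}$ is constructed by induction on energy. It uses the moduli spaces of stable disks of energy at most that of $\beta$, bounded by the fibers between the two base points. In particular, the mirror over an open subset of $B_0$ depends only on $X$ and on the fibers over that subset.

\begin{lem}\label{lem_local}
Let $\pi,\pi'$ be admissible, and let $\chi:U\to U'$ and $\Psi:N\to N'$ be as in Definition \ref{def_gross}. Suppose that all stable disks of area at most $4E$ bounded by smooth fibers over $U$ and $U'$ lie in $N$ and $N'$. Then the two mirrors are $E$-isomorphic over $U\setminus\Delta$.
\end{lem}

\begin{proof}
Choose a locally finite cover by polytopes small enough for both constructions. We also require that the energies of the class of a holomorphic disk at any two points of adjacent polytopes differ by a factor less than two. This holds when the diffeomorphisms in Fukaya's trick are $C^1$-close to the identity.

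A term of \eqref{eq_glue} with $E_\beta(q)\le E$ at some point $q$ of an overlap then has energy less than $2E$ at the base points. The construction up to that energy involves only disks of area less than $4E$. The map $\Psi$ identifies the moduli spaces of these disks, together with their orientations and neighborhoods of their images. We use the same metrics and perturbations for them on both sides, and continue the induction on energy separately.

The two sums in \eqref{eq_glue} then differ by a section of $\cO^{>E}$. By Lemma \ref{lem_torus}(c), the identity maps of the charts form an $E$-isomorphism. By Theorem \ref{thm_ff}, these choices compute the two mirrors.
\end{proof}

\section{T-duality matching and dual singular fibers}\label{s_match}

\subsection{Proof of Theorem \ref{thm_main}}
Put $Z=X_0^\vee$. We first show that near each $p\in\Delta$, the fibration $Z$ is isomorphic to the smooth part of a model.

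In case (2), Lemma \ref{lem_local} and Theorem \ref{thm_local} give both hypotheses of Theorem \ref{thm_rigid}. The claim follows.

In case (1), use the notation of \S\ref{ss_fib}. Let $M$ be the model of $\pi_\st$, and identify $D$ with a subset of its base through $\chi$. Let $\pi'$ be a standardization of $\pi$ in $D'$, with mirror $Z'$. By Lemma \ref{lem_st}, all disks in $X_\st$ bounded by fibers over $\chi(D_2)$ lie in $\Psi(N)$. Proposition \ref{prop_confine} and Lemma \ref{lem_local} then show that $Z'$ satisfies (A) and (B) over $D_2$, with $\epsilon$ independent of $D'$.

By Theorem \ref{thm_rigid}, there is an open rectangle $U\ni p$, independent of $D'$, such that $Z'\cong M$ over $U\setminus\{p\}$. Since $\pi'=\pi$ outside $D'$, we get $Z\cong M$ over $U\setminus\overline{D'}$. Let $\overline{D'}$ run through compact rectangles $K_1\supset K_2\supset\cdots$ in $U$ shrinking to $p$. We obtain isomorphisms
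\[
\phi_i:Z|_{U\setminus K_i}\longrightarrow M|_{U\setminus K_i}.
\]
By Lemma \ref{lem_hartogs}(b), $\phi_i\circ\phi_{i+1}^{-1}$ extends to an automorphism of $M|_U$. Composing $\phi_{i+1}$ with it, we arrange inductively that $\phi_{i+1}$ extends $\phi_i$. The union of the $\phi_i$ is an isomorphism over $U\setminus\{p\}$, as claimed.

In both cases, we now glue the models to $Z$ along these isomorphisms. Where two models overlap, the transition map extends uniquely over $\Delta$ by Lemma \ref{lem_hartogs}(c). Uniqueness gives the cocycle condition. The result is a map $f:\sY\to B$ that is locally on $B$ a torus chart or a model. Hence $\sY$ is smooth and separated, and $f$ is a proper, tropically continuous surjection with singular locus $\Delta$.

This proves (i). Condition (iii) holds by construction, and (ii) follows from Theorem \ref{thm_ff}. Given two such extensions, the identity of $Z$ extends uniquely to an isomorphism between them, by Lemma \ref{lem_hartogs}(c). \qed

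\begin{rmk}
In \cite[\S1.3]{Y1} it is suggested that tropical continuity might determine the extension. Some further condition is needed, since blowing up a $\Lambda$-point of a singular fiber preserves tropical continuity and (i)--(iii). Lemma \ref{lem_hartogs}(a) describes our extension intrinsically: $f_*\cO_\sY=j_*(\pi_0^\vee)_*\cO_{X_0^\vee}$.
\end{rmk}

\subsection{Examples in higher dimensions}\label{ss_products}
Take a nodal fibration on a K3 surface $S$ and standardize it at every node. Take its product with the linear fibration on $(\R^2/2\pi\Z^2)^{n-2}$. We check that the product is admissible and of Gross type.

For a product almost complex structure, every disk is constant in the torus factor, since the relative $\pi_2$ of that factor vanishes. Proposition \ref{prop_generic}(a) gives admissibility. Proposition \ref{prop_confine}(b) gives the condition on disks in $X$.

For $X'$, use the toric K\"ahler form on $\C^n$ whose symplectic potential in the moment coordinates $\ell_i\ge0$ is
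\[
\tfrac12\ell_1\log\ell_1+\tfrac12\ell_2\log\ell_2+\sum_{i\ge3}\Bigl(\tfrac12(\ell_i-\ell_2)^2+\gamma(\ell_i)\Bigr),
\]
up to a linear term. Here $\gamma$ is convex, vanishes for $\ell\ge1$, and differs from $\frac12\ell\log\ell$ by an affine function near $0$. Where all $\ell_i-\ell_2>1$ for $i\ge3$, the Gross fibration is the K\"ahler product of $\pi_\st$ with fibrations of flat half-cylinders.

Given $E$, consider fibers on which all these $\ell_i-\ell_2$ are large. By monotonicity in the cylinder factors, disks of area at most $E$ bounded by such fibers stay in the product region. They are then constant in the cylinder factors, and Lemma \ref{lem_st} applies.

\section{Compact Calabi--Yau manifolds}\label{s_compact}

\subsection{The mirror of a K3 surface}

\begin{prop}\label{prop_k3}
In Theorem \ref{thm_main}(1), suppose that $B$ is a sphere. Then $\sY$ is a K3 surface.
\end{prop}

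\begin{proof}
The space $\sY$ is smooth, separated, compact and without boundary, hence proper. It is connected because $X_0^\vee$ is connected and dense.

We show that $H^1(B,\cO^{>0})=0$ by shrinking a cover, as in the Cartan--Serre finiteness argument. Cover $B$ by the interiors $P_i^\circ$ of finitely many boxes and squares in torus charts, so that each node lies in only one $P_i$. Choose an open cover by sets $W_i\Subset P_i^\circ$. For $i\ne l$, cover $\overline W_i\cap\overline W_l$ by finitely many squares whose concentric doubles lie in torus charts inside $P_i^\circ\cap P_l^\circ$. Let $\eta$ be the smallest half-side of all these squares.

A nonconstant integral affine function that is positive on a doubled square exceeds $\eta$ on the original square. By Lemma \ref{lem_torus}(a), any section of $\cQ^\eta$ on $P_i^\circ\cap P_l^\circ$ therefore restricts on $W_i\cap W_l$ to a section of the constant subsheaf $\Lambda^{>0}/\Lambda^{>\eta}$.

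By Lemmas \ref{lem_torus}(a) and \ref{lem_vanish}(a), every class in $H^1(B,\cQ^\eta)$ is represented by a \v Cech cocycle for the cover $\{P_i^\circ\}$. Restricting to $\{W_i\}$, we see that it comes from $H^1(B,\Lambda^{>0}/\Lambda^{>\eta})=0$. Thus $H^1(B,\cQ^\eta)=0$.

It follows that every $\cO^{>0}$-torsor has compatible sections modulo $\cO^{>m\eta}$ for all $m$. We have $\cO^{>0}=\varprojlim_m\cQ^{m\eta}$ on $B_0$ by Lemma \ref{lem_torus}(a), and at the nodes by Lemmas \ref{lem_vanish}(b) and \ref{lem_hartogs}(a). So the torsor has a section, and $H^1(B,\cO^{>0})=0$.

Since $\cO=\bigcup_cT^{-c}\cO^{>0}$ and $B$ is compact, $H^1(B,\cO)=0$. Each point of $B$ has a neighborhood basis with affinoid preimages. Tate acyclicity then gives $H^1(\sY,\cO_\sY)=0$.

Finally, orient $B$. On each oriented torus chart take the form $d\log z_1\wedge d\log z_2$. On each model $xy=1+u$ take the nowhere vanishing form
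\[
\pm\frac{dx\wedge dy}{u}=\pm\,d\log x\wedge d\log u=\pm\,d\log u\wedge d\log y,
\]
with the sign given by the orientation. Two torus charts differ by a monomial change of coordinates and a map as in Lemma \ref{lem_torus}(c). So the ratios of these forms lie in $1+\cO^{>0}$. The logarithm identifies this sheaf with $\cO^{>0}$, whose first cohomology vanishes. Hence the canonical bundle is trivial.
\end{proof}

\subsection{Proof of Theorem \ref{thm_surface}}
The surface $X$ is a torus or a K3 surface. Put $\kappa=[\omega]$. By \cite[Theorem 1.1]{EV}, which builds on \cite{AS,SS}, every Maslov-zero Lagrangian torus in $(X,\omega)$ has nonzero homology class. So if the conjecture holds, the Poincar\'e dual of a smooth fiber is a class $e$ as required. If $\kappa$ is rational, then $\kappa^\perp$ is an indefinite lattice of rank at least five, and $e$ exists by Meyer's theorem.

Conversely, let $e$ be given. We may take it to be primitive. If $X$ is a torus, Moser's argument lets us assume that $\omega$ is translation invariant. The class $e$ is dual to a linear Lagrangian subtorus. Its translates form a graded fibration with $\Delta=\varnothing$, and Theorem \ref{thm_main} applies.

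Now let $X$ be a K3 surface. We find a nodal fibration by the usual hyperk\"ahler rotation; see \cite[Chapter VIII]{BHPV} for the facts on periods. Let $\mathcal D$ be the $19$-dimensional complex manifold of periods orthogonal to $e$. The periods
\[
\sigma=\kappa+i\kappa',\qquad \kappa'\in\{\kappa,e\}^\perp,\quad\kappa'^2=\kappa^2,
\]
form a nonempty real submanifold $R$ of $\mathcal D$. Its tangent space $i\{\kappa,\kappa',e\}^\perp$ is a real form of the tangent space of $\mathcal D$. So $R$ meets every nowhere dense analytic subset in a set of measure zero.

For almost all $\kappa'$, an integral class orthogonal to $\sigma$ lies in the span of $\kappa$ and $e$, and is therefore a multiple of $e$. A K3 surface $X'$ with such a period has N\'eron--Severi group $\Z e$. It thus has an elliptic fibration with fiber class $\pm e$ and irreducible fibers. This fibration persists under small deformations in $\mathcal D$. The deformations having a non-nodal singular fiber form an analytic subset, which is nowhere dense by Moishezon's theorem \cite[Part II]{Moi}. So we can choose $\sigma\in R$ for which all singular fibers are nodal curves.

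Let $\Omega'$ be the holomorphic form on $X'$ with class $\sigma$. After hyperk\"ahler rotation, $\operatorname{Re}\Omega'$ is a K\"ahler form of class $\kappa$, and the elliptic fibration is a nodal special Lagrangian fibration.

By the Torelli theorem and the surjectivity of the period map, marked K3 surfaces with K\"ahler class $\kappa$ are parametrized by the periods in $\kappa^\perp$ that are orthogonal to no $(-2)$-class in $\kappa^\perp$. This space has two components. They are exchanged by conjugating the complex structure and negating both the K\"ahler form and the marking. By Moser's argument, $(X',\operatorname{Re}\Omega')$ is symplectomorphic to $(X,\omega)$ or to $(X,-\omega)$. In either case $(X,\omega)$ has a nodal Lagrangian fibration. It is graded, because the trivialization of the canonical bundle is unique up to homotopy.

Theorem \ref{thm_main} now gives the conjecture. The base of any nodal fibration on $X$ is a simply connected closed surface, so Proposition \ref{prop_k3} completes the proof. \qed

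\subsection{Proof of Theorem \ref{thm_counter}}
We use a torus quotient of the kind studied in \cite{BG}, and the lifting argument of \cite[\S9]{AS}. Let $\zeta=e^{2\pi i/3}$ and $C=\C/\Z[\zeta]$, and let $\tau\in C$ be a nonzero point fixed by $\zeta$. An element $(k,l)$ of $\Gamma=(\Z/3)^2$ acts on $A=C^6$ by
\[
z\longmapsto\bigl(\zeta^kz_1+l\tau,\ \zeta^lz_2+k\tau,\ \zeta^{-k-l}z_3+k\tau,\ \zeta^{k-l}z_4+k\tau,\ \zeta^{k-l}z_5,\ \zeta^{k-l}z_6\bigr).
\]
Every nonzero element acts as a nonzero translation on one of the first four factors, so the action is free. All linear parts have determinant one. Hence $X=A/\Gamma$ is smooth and projective, with trivial canonical bundle.

The four characters $k$, $l$, $-k-l$, $k-l$ are nontrivial, and no two are equal or conjugate. So the representation $V=\C^6$ and its square $V\otimes V$ have no invariant vectors. This gives $h^{1,0}=h^{2,0}=0$ and $H^1(X,T_X)=(V\otimes V)^\Gamma=0$. It also shows that every $\Gamma$-invariant real subspace of $V$ is complex. Indeed, such a subspace is the sum of its intersections with the four isotypic components, and on each component some element of $\Gamma$ acts as $\zeta$.

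Suppose that a fibration as in the theorem exists for some K\"ahler form. Let $\omega_A$ be the pullback of that form to $A$. The preimage of $X_0$ in $A$ is connected, by the condition on $\pi_1$. It is fibered by graded Lagrangian tori $L$, the components of the preimages of the fibers. The image $W$ of $H_1(L;\R)$ in $H_1(A;\R)=V$ is therefore independent of $L$. Since $\Gamma$ permutes these tori, $W$ is $\Gamma$-invariant, and hence complex.

On the other hand, $W$ is isotropic for the translation-invariant K\"ahler form cohomologous to $\omega_A$. So $W=0$, and $L$ lifts to the universal cover of $A$. By Moser's argument, this cover is the standard symplectic $\R^{12}$. We have obtained a closed embedded Lagrangian torus in $\R^{12}$ with zero Maslov class. By Viterbo's theorem \cite{Vit}, no such torus exists. \qed

\end{document}
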